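\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\holim}{\operatorname*{holim}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\Si}{\Sigma^{\infty}}
\newcommand{\Oi}{\Omega^{\infty}}
\newcommand{\sm}{\wedge}
\newcommand{\xra}{\xrightarrow}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Recovering a finite spectrum from its infinite loop space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The telescopic functors of Bousfield and Kuhn recover each periodic localization $L_{T(n)}X$ of a spectrum $X$ from the space $\Oi X$. We show that, if $X$ is finite, this space determines the whole $p$--completion of $X$. No connectivity is assumed, so any iterated loop space or connected cover of $\Oi X$ does equally well. More precisely, the functor $\Oi$, from the homotopy category of $p$--completed finite spectra to the full subcategory of based spaces spanned by its values, has a left inverse. In particular $\Oi$ is faithful on finite spectra, as predicted both by Freyd's generating hypothesis and by the chromatic splitting conjecture.

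We also show that the Goodwillie tower of $\Si\Oi X$ splits after dualization into the $p$--complete sphere, for every finite $X$. It follows that, for every spectrum $X$, the associated spectral sequence in $p$--adic stable cohomotopy collapses at $E_1$.

The proofs use the Segal conjecture to build deloopings out of mapping spaces.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $X$ be a spectrum and $\Oi X$ its zeroth space. Starting from Arone's models for mapping spaces \cite{arone}, Ahearn and Kuhn \cite{ak} describe the Goodwillie tower of $\Si\Oi X$. It consists of natural maps
$$ e_j:\Si\Oi X\to P_jX,\qquad \cdots\to P_2X\to P_1X=X,$$
and the fiber of $P_jX\to P_{j-1}X$ is the extended power $D_jX=(X^{\sm j})_{h\Sigma_j}$. The purpose of this tower is to relate invariants of the space $\Oi X$ to invariants of the spectrum $X$, and it converges when $X$ is $0$--connected.

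Without a connectivity hypothesis, it is unclear that the space retains much of the spectrum. If $X$ is a finite spectrum with cells in very negative dimensions, then $\Oi X$ is assembled from homotopy groups lying far above all of those cells. The main positive result is chromatic. At each prime $p$ and each height $n\geq1$, Bousfield and Kuhn construct a functor $\Phi_n$ on spaces with $\Phi_n\Oi X\simeq L_{T(n)}X$ \cite{k1,bousfield}. Kuhn uses this to split the tower after $T(n)$--localization \cite{k2}; see \cite{bhs} for recent developments. These functors recover the monochromatic layers of $X$ one at a time, and do not say how the layers are attached to each other.

In this paper we recover a finite spectrum itself, and we prove a corresponding splitting theorem for the tower.

Fix a prime $p$, and write $\wh X$ for the $p$--completion of $X$. Spaces and maps are based. Finite spectra may have cells in negative dimensions.

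\subsection{The Recovery Theorem}

In our main result, the maps between zeroth spaces are arbitrary maps of based spaces.

\begin{thm}\label{recovery}
For all finite spectra $X$ and $Y$, there are homomorphisms
$$\Phi:[\Oi\wh X,\Oi\wh Y]\to[\wh X,\wh Y]$$
such that
\begin{enumerate}
\item $\Phi(\Oi g)=g$ for every map of spectra $g:\wh X\to\wh Y$, and
\item $\Phi(f'\circ f)=\Phi(f')\circ\Phi(f)$ whenever $f$ and $f'$ are composable.
\end{enumerate}
\end{thm}

Since the theorem applies to all desuspensions of $X$ and $Y$, no low dimensional information about the spaces is needed. Write $M\langle c\rangle$ for the $c$--connected cover of a space $M$.

\begin{cor}\label{classification}
For finite spectra $X$ and $Y$, the following are equivalent.
\begin{enumerate}
\item The spaces $(\Oi X)\langle c\rangle$ and $(\Oi Y)\langle c\rangle$ are homotopy equivalent for some $c$.
\item The spectra $X$ and $Y$ are equivalent after completion at each prime.
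\end{enumerate}
Moreover, if $(\Oi X)\langle c\rangle$ is a homotopy retract of $(\Oi Y)\langle c\rangle$, then $\wh X$ is a wedge summand of $\wh Y$ at each prime.
\end{cor}

\begin{cor}\label{faithful}
Let $Y$ be a finite spectrum. Let $g$ be either a map $X\to Y$ with $X$ finite, or a map $X\to\wh Y$ with $X$ arbitrary. If $\Oi g$ is null on some connected cover of $\Oi X$, then $g$ is null.
\end{cor}

If $X$ is the suspension spectrum of a space $Z$, then $\Oi g$ trivially determines $g$, by restriction along $Z\to\Oi X$. For general finite spectra, faithfulness of $\Oi$ seems to have been known only as a consequence of conjectures. It follows at once from Freyd's generating hypothesis \cite{freyd}, which asserts that $\pi_*$ is faithful. (If $\Oi g$ is null then $\pi_*g$ has finitely generated image, and Freyd shows that the hypothesis then forces $g=0$.) Through the functors $\Phi_n$, it also follows from the weak chromatic splitting conjecture, which would embed $\wh X$ as a summand in the product of its $K(n)$--localizations \cite{hovey}. Counterexamples to the latter conjecture have recently been announced \cite{openai}. Our argument uses no chromatic theory.

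There is also a consequence for the mapping spaces studied in \cite{arone,ak}, outside the range in which their towers converge.

\begin{cor}\label{mapping}
Let $K$ and $L$ be finite complexes and $c$ an integer. Suppose that, for infinitely many $m$, either
$$\Omega^{m+c}\Sigma^mK\simeq\Omega^{m+c}\Sigma^mL\quad\text{or}\quad \Map(\Sigma^{m+c}K,S^m)\simeq\Map(\Sigma^{m+c}L,S^m).$$
Then $\Si K$ and $\Si L$ are equivalent after completion at each prime.
\end{cor}

\subsection{The Splitting Theorem}

For a spectrum $E$, let $E^\vee=F(E,\wh S)$ be its dual with respect to the $p$--complete sphere.

\begin{thm}\label{splitting}
For each finite spectrum $X$, there are maps
$$\lambda_i:(\Si\Oi X)^\vee\to(D_iX)^\vee,\qquad i\geq1,$$
such that, for all $j$, the composite
$$(P_jX)^\vee\xra{e_j^\vee}(\Si\Oi X)^\vee\xra{(\lambda_1,\dots,\lambda_j)}\prod_{i=1}^j(D_iX)^\vee$$
is an equivalence.
\end{thm}

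\begin{cor}\label{collapse}
Let $X$ be any spectrum and $Y$ a finite spectrum. Then each map
$$e_j^*:\wh Y^*(P_jX)\to\wh Y^*(\Si\Oi X)$$
is injective, and the spectral sequence obtained by applying $\wh Y^*$ to the tower collapses at $E_1$.
\end{cor}

This is the analogue, for stable cohomotopy, of Kuhn's theorem for Morava $E$--theory \cite{k2}. Nothing of the kind holds in ordinary cohomology, where the spectral sequence has many differentials \cite{km}. For $X=S^{-1}$, even $e_1^*$ is zero there.

\subsection{Delooping by mapping spaces}

Both theorems come from one observation. Mapping a finite complex into $\Oi X$ can only produce further loop spaces of $X$, but mapping a classifying space into it can produce deloopings. By the Segal conjecture, the dual of the classifying space of a torus of rank $k$ has a $k$--sphere as a summand. Thus $\Oi\Sigma^k\wh X$ is a retract of a space of maps into $\Oi\wh X$.

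This is enough for the Splitting Theorem. For the Recovery Theorem we must isolate this one sphere by operations that commute with \emph{all} maps of spaces. We do so in two steps. We first divide out by everything inflated from proper quotient groups. We then take invariants under a group of automorphisms of order prime to $p$, chosen so that it removes all remaining cells of dimension between $k$ and $3k$.

The ingredients are classical. The stable cohomotopy of the classifying space of a torus is studied in \cite{ravenel,cdd}, and our limit over transfers occurs in \cite{bhm,cdd}. Summands cut out by the multiplicative group of a finite field go back to Campbell and Selick \cite{cs}, and the estimate behind our gap is a variant of one of Quillen's \cite{quillen}. Our passage from the first stage of the tower to the others follows the pattern of \cite{k2}.

\subsection{Organization of the paper}

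Section \ref{background} collects what we need about completions and the Segal conjecture. Section \ref{sphere} locates the sphere in the dual of a classifying space. The Recovery Theorem and its corollaries are proved in section \ref{recovery section}, and the Splitting Theorem in section \ref{splitting section}. Section \ref{examples} shows by examples that finiteness cannot be dropped.

\section{Background material}\label{background}

\subsection{Completions and limits}

Homology and cohomology have coefficients in $\F_p$. A spectrum is \emph{$m$--connective} if its homotopy groups vanish below degree $m$. We use the following standard facts.

\begin{enumerate}
\item[(a)] If $X$ is finite, then $\wh X=\wh S\sm X$. For finite $Z$, the group $[Z,\wh X]=[Z,X]\otimes\Z_p$ is a finitely generated $\Z_p$--module. Such modules are compact, so towers of them have no $\lim^1$, and there are no essential phantom maps into $\wh X$. An additive map between two such modules is continuous, and hence $\Z_p$--linear.

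\item[(b)] Let $C$ be $p$--complete and bounded below, with $H_i(C)=0$ for $i<m$. Then $C$ is $m$--connective and $\pi_m(C)\to H_m(C)$ is onto. Indeed, the first nonzero homotopy group of $C$ is Ext--$p$--complete, so it is nonzero modulo $p$, and the Hurewicz theorem applies.

\item[(c)] If $\{C_r\}$ is a tower of $0$--connective spectra with homology of finite type, then $H_*(\holim_rC_r)=\lim_rH_*(C_r)$. This holds because $H\F_p$ has finitely many cells in each dimension.
\end{enumerate}

Group actions on spectra are understood in the Borel sense.

\subsection{The Segal conjecture}\label{segal}

For a finite group $G$, let $\K(G)$ be the spectrum obtained by group completing the groupoid of finite $G$--sets under disjoint union. Thus $\K(1)=S$. Viewing a $G$--set as a family of finite sets over $BG$ defines a map
$$\gamma:\K(G)\to F(BG_+,S).$$
Both sides are contravariant in $G$ and carry external products. The map $\gamma$ respects these structures coherently, as group completion is a symmetric monoidal functor \cite{ggn}. We use the Segal conjecture in the following form \cite{carlsson,lmm}.

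\begin{thm}[Carlsson]\label{segal thm}
If $G$ is a finite $p$--group, then $\gamma$ induces an equivalence $\wh\K(G)\simeq(BG_+)^\vee$.
\end{thm}

Suppose now that $G$ is abelian. Sorting the points of a $G$--set by their stabilizers gives a splitting
\begin{equation}\label{tomdieck}
\K(G)\simeq\bigvee_{H\leq G}\K_H(G).
\end{equation}
Inflation $\K(G/H)\to\K(G)$ is the inclusion of the summands indexed by the subgroups containing $H$. The summand $\K_0(G)$ of free $G$--sets is $\Si BG_+$, by the Barratt--Priddy--Quillen theorem. Under this identification, restriction to a subgroup $G'\leq G$ is the transfer $\Si BG_+\to\Si BG'_+$, and the external product is the usual equivalence $\Si BG_+\sm\Si BG''_+\simeq\Si B(G\times G'')_+$.

\section{A sphere in the dual of a classifying space}\label{sphere}

\subsection{A limit over transfers}

Let $A$ be a group isomorphic to $(\Z/p^\infty)^k$, with $k\geq1$. For $r\geq1$, let $A_r$ be its subgroup of elements killed by $p^r$. Theorem \ref{segal thm} gives
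$$(BA_+)^\vee\simeq\holim_r\wh\K(A_r),$$
where the limit is taken over restrictions.

\begin{defn}
Let $\LL(A)=\holim_r\wh\K_0(A_r)$, and let $\iota:\LL(A)\to(BA_+)^\vee$ be induced by the inclusions of free $A_r$--sets.
\end{defn}

The spectrum $\LL(A)$ is $p$--complete and bounded below. Automorphisms of $A$ act on it, and $\iota$ is equivariant.

\begin{lem}\label{free part}
The map $\iota$ has a left inverse that is equivariant for the automorphisms of $A$.
\end{lem}

\begin{proof}
Send an $A_r$--set to its subset of points with trivial stabilizer. This is a symmetric monoidal functor of groupoids. It is the identity on free sets and commutes with automorphisms. It also commutes with restriction from $A_{r+1}$ to $A_r$, because every nonzero subgroup of $A_{r+1}$ meets $A_1$, and hence $A_r$, nontrivially. Now complete and pass to the limit.
\end{proof}

Let $V$ be the $\F_p$--linear dual of $A_1$. Write $\Lambda^*V$ for the exterior algebra with $V$ in degree $1$, and $S^*V$ for the symmetric algebra with $V$ in degree $2$.

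\begin{prop}\label{homology}
As a representation of the automorphism group of $A$, $H_*(\LL(A))$ is dual to $\Lambda^kV\otimes S^*V$. If $A'$ is a second such group, the product $\LL(A)\sm\LL(A')\to\LL(A\times A')$ is an equivalence after completion.
\end{prop}

\begin{proof}
By (c), $H_*(\LL(A))$ is dual to the colimit of the groups $H^*(BA_r)$ under corestriction. For $r\geq2$ there is a natural isomorphism
$$H^*(BA_r)\cong\Lambda^*V\otimes S^*V.$$
The exterior generators span $H^1(BA_r)$, which is identified with $V$ through the isomorphism $p^{r-1}:A_r/p\to A_1$. The polynomial generators are the reductions of the first Chern classes of characters. Restriction from $A_{r+1}$ to $A_r$ is the identity on $S^*V$.

Suppose that $k=1$, with generators $x$ and $y$ in degrees $1$ and $2$. Corestriction is multiplication by $p$ on $H^0$, and so is zero there. On $H^1$ it is induced by the group theoretic transfer $A_{r+1}\to A_r$, which is multiplication by $p$ and is onto. So it is an isomorphism on $H^1$. By the projection formula, corestriction kills $y^i$ and sends $xy^i$ to a unit multiple of $xy^i$.

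The corestriction for a product of groups is the tensor product of the corestrictions. So, for general $k$, it kills $\Lambda^iV\otimes S^*V$ for $i<k$, and it carries $\Lambda^kV\otimes S^*V$ isomorphically to itself. This proves the first statement. The second follows from this description and the K\"unneth theorem, by (b).
\end{proof}

\subsection{Isolating the bottom cell}\label{gap section}

Let $q=p^k$, and let $\mathcal O$ be the ring of Witt vectors of $\F_q$. In this subsection we take
$$A=\mathcal O[1/p]/\mathcal O.$$
Let $U\subset\mathcal O^\times$ consist of the Teichm\"uller lifts of the elements of $\F_q^\times$ of norm $1$ over $\F_p$. This is a cyclic group of order
$$N=1+p+\dots+p^{k-1},$$
and it acts on $A$ by multiplication. Put $L_k=\LL(A)^{hU}$. Since $N$ is prime to $p$, $L_k$ is a summand of $\LL(A)$, and $\pi_*(L_k\sm E)=\pi_*(\LL(A)\sm E)^U$ for all spectra $E$.

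\begin{lem}\label{digits}
If a sum of $j\geq1$ powers of $p$ is divisible by $N$, then $j\geq k$.
\end{lem}

\begin{proof}
Take such a sum with $j$ minimal. As $p^k\equiv1\pmod N$, we may assume that all exponents lie between $0$ and $k-1$. No exponent occurs $p$ or more times, since $p$ equal terms could be replaced by one. So the sum is at most $p^k-1$, and it equals $aN$ for some $a$ with $1\leq a\leq p-1$. Each of the $k$ digits of $aN$ in base $p$ is $a$, and so $j=ak$.
\end{proof}

\begin{prop}\label{gap}
There is a map $\sigma_k:\wh S^k\to L_k$ whose cofiber $C_k$ is $3k$--connective.
\end{prop}

\begin{proof}
An element $u\in U$ acts on $A_1\cong\F_q$ with eigenvalues $u,u^p,\dots,u^{p^{k-1}}$ modulo $p$. Their product is $1$, so $U$ acts trivially on $\Lambda^kV$. After extending scalars to $\F_q$, the characters of $U$ occurring in $S^jV$ are $u\mapsto u^{-s}$, where $s$ is a sum of $j$ powers of $p$. By Lemma \ref{digits}, $(S^jV)^U=0$ for $0<j<k$.

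By Proposition \ref{homology}, the homology of $L_k$ in degrees less than $3k$ is therefore a single copy of $\F_p$ in degree $k$. By (b), a generator is represented by a map $\sigma_k:\wh S^k\to L_k$. Applying (b) to the cofiber completes the proof.
\end{proof}

\subsection{Splitting off the bottom cell}

The next result is needed only for the Splitting Theorem.

\begin{prop}\label{retraction}
Let $A\cong(\Z/p^\infty)^k$. There is a map $t:S^k\sm BA_+\to\wh S$ such that, for each $j\geq 1$, the map
$$\wh S\sm(S^k)^{\sm j}\to(BA^j_+)^\vee$$
adjoint to the $j$--fold product of $t$ has a $\Sigma_j$--equivariant left inverse.
\end{prop}

\begin{proof}
When $k=1$, the transfers of the circle bundles $BA_r\to\CP^\infty$ are compatible as $r$ varies. By the Gysin sequence they are isomorphisms on homology in odd degrees. So they identify $\LL(A)$ with the completion of $\Sigma\Si\CP^\infty_+$, as in \cite{bhm}, and $\wh S^1$ is a retract of this. By the second part of Proposition \ref{homology}, for every $k$ there is then a map $\sigma:S^k\to\LL(A)$ whose completion has a left inverse.

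Let $t$ be adjoint to $\iota\circ\sigma$. The map in the statement is the completion of the equivariant composite
$$(S^k)^{\sm j}\xra{\sigma^{\sm j}}\LL(A)^{\sm j}\to\LL(A^j)\xra{\iota}(BA^j_+)^\vee.$$
After completion, the first map has an equivariant left inverse, namely the $j$--fold smash power of the left inverse of $\sigma$. The second becomes an equivalence, by Proposition \ref{homology}. The third has an equivariant left inverse, by Lemma \ref{free part}.
\end{proof}

\section{The Recovery Theorem}\label{recovery section}

\subsection{An invariant of spaces}

Fix $k\geq1$, and let $A$ and $U$ be as in \S\ref{gap section}.

\begin{defn}
Let $M$ be a space, $Z$ a finite complex, and $G$ a finite abelian $p$--group. Let $R(G;Z,M)$ be the cokernel of the map of abelian groups
$$\bigoplus_{0\neq H\leq G}[B(G/H)_+\sm Z,\Omega^2M]\to[BG_+\sm Z,\Omega^2M]$$
induced by the quotient homomorphisms.

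If $H$ is a nonzero subgroup of $A_{r+1}$, then $H\cap A_r\neq0$. Restriction therefore induces maps $R(A_{r+1};Z,M)\to R(A_r;Z,M)$, and these commute with the action of $U$. Define
$$\Psi_k(Z,M)=\Bigl(\lim_rR(A_r;Z,M)\Bigr)^U.$$
\end{defn}

Only maps of spaces enter into this definition. So $\Psi_k$ is a functor to abelian groups, contravariant in $Z$ and covariant in $M$, on the homotopy category of based spaces.

Now let $X$ be a finite spectrum. The map $\sigma_k$ of Proposition \ref{gap}, followed by $\iota$, has adjoints
$$t_r:BA_{r+}\sm S^k\to\wh S.$$
Up to homotopy, these are $U$--invariant and compatible with restriction. A stable map $z:Z\to\Sigma^{k-2}\wh X$ determines stable maps
$$BA_{r+}\sm\Sigma^2Z\xra{1\sm z}BA_{r+}\sm S^k\sm\wh X\xra{t_r\sm1}\wh S\sm\wh X\to\wh X,$$
that is, elements of $[BA_{r+}\sm Z,\Omega^2\Oi\wh X]$. This defines a homomorphism
$$\tau:[\Si Z,\Sigma^{k-2}\wh X]\to\Psi_k(Z,\Oi\wh X),$$
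which is natural for maps of the complex $Z$ and for maps of the spectrum $\wh X$.

\begin{prop}\label{deloop}
Suppose that the cells of $X$ have dimension at least $-d$, and that $\dim Z+3<3k-d$. Then $\tau$ is an isomorphism.
\end{prop}

\begin{proof}
Let $E$ be the finite spectrum $F(\Si\Sigma^2Z,X)$. For a finite abelian $p$--group $G$, Theorem \ref{segal thm} gives isomorphisms
$$[BG_+\sm Z,\Omega^2\Oi\wh X]\cong\pi_0((BG_+)^\vee\sm E)\cong\pi_0(\wh\K(G)\sm E),$$
natural in $G$. In terms of \eqref{tomdieck}, the images of the inflations from proper quotients generate exactly the sum of the summands with $H\neq0$. Hence the inclusion of free $G$--sets induces an isomorphism
$$\pi_0(\wh\K_0(G)\sm E)\cong R(G;Z,\Oi\wh X).$$
For $G=A_r$, these isomorphisms commute with restriction and with $U$. The groups involved are finitely generated $\Z_p$--modules, so there is no $\lim^1$ term, and we obtain
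$$\Psi_k(Z,\Oi\wh X)\cong\pi_0(\LL(A)\sm E)^U=\pi_0(L_k\sm E).$$

Under this isomorphism, $\tau$ is the map induced by $\sigma_k\sm1_E$. It thus lies in an exact sequence
$$[\Sigma^3Z,C_k\sm X]\to[\Sigma^2Z,\Sigma^k\wh X]\xra{\tau}[\Sigma^2Z,L_k\sm X]\to[\Sigma^2Z,C_k\sm X]$$
of groups of stable maps. The two outer groups vanish, since $C_k\sm X$ is $(3k-d)$--connective.
\end{proof}

\subsection{Proof of the Recovery Theorem}

Fix $d\geq0$ and $k\geq3d+4$, and put $n=k-2-d$. Call a finite complex \emph{admissible} if its cells, apart from the basepoint, have dimensions between $n$ and $n+2d$. Since $n+2d\leq2n-2$, the Freudenthal suspension theorem has two consequences. Every stable map between admissible complexes is the stabilization of a map of spaces. And if $X$ is a finite spectrum with cells in dimensions between $-d$ and $d$, then $\Sigma^{k-2}X\simeq\Si Z_X$ for some admissible $Z_X$.

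\begin{lem}\label{yoneda}
Let $X$ and $Y$ be finite spectra with cells in dimensions between $-d$ and $d$. Let
$$\theta:[\Si Z,\Sigma^{k-2}\wh X]\to[\Si Z,\Sigma^{k-2}\wh Y]$$
be a family of homomorphisms, natural for maps between admissible complexes $Z$. Then there is a unique $g\in[\wh X,\wh Y]$ such that $\theta$ is composition with $\Sigma^{k-2}g$.
\end{lem}

\begin{proof}
Let $\eta:\Si Z_X\to\Sigma^{k-2}\wh X$ be the completion map. Since $\wh Y$ is complete, there is a unique $g$ with $\theta(\eta)=\Sigma^{k-2}g\circ\eta$. By naturality, $\theta$ agrees with composition with $\Sigma^{k-2}g$ on all elements $\eta\circ\Si h$, where $h:Z\to Z_X$ is a map of spaces. These elements generate $[\Si Z,\Sigma^{k-2}\wh X]$ over $\Z_p$, and both homomorphisms are $\Z_p$--linear by (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{recovery}]
Let $f:\Oi\wh X\to\Oi\wh Y$ be a map of spaces. Choose $d$ so that the cells of $X$ and $Y$ have dimensions between $-d$ and $d$, and let $k\geq3d+4$. If $Z$ is admissible, then
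$$\dim Z+3\leq k+d+1<3k-d,$$
so Proposition \ref{deloop} applies to both $X$ and $Y$. By Lemma \ref{yoneda}, there is a unique $\Phi^{(k)}(f)\in[\wh X,\wh Y]$ such that, for all admissible $Z$, the homomorphism
$$\tau^{-1}\circ\Psi_k(Z,f)\circ\tau:[\Si Z,\Sigma^{k-2}\wh X]\to[\Si Z,\Sigma^{k-2}\wh Y]$$
is composition with $\Sigma^{k-2}\Phi^{(k)}(f)$. By uniqueness, this does not depend on $d$.

Uniqueness also gives the following three identities, each for all sufficiently large $k$:
\begin{align*}
\Phi^{(k)}(\Oi g)&=g,\\
\Phi^{(k)}(f'\circ f)&=\Phi^{(k)}(f')\circ\Phi^{(k)}(f),\\
\Phi^{(k)}(f_1+f_2)&=\Phi^{(k)}(f_1)+\Phi^{(k)}(f_2).
\end{align*}
The first holds because $\tau$ is natural in $\wh X$, and the second because $\Psi_k$ is a functor. The third holds because the H--space structure of $\Oi\wh Y$ induces the loop addition on $[-,\Omega^2\Oi\wh Y]$.

It remains to remove the dependence on $k$. Fix a nonprincipal ultrafilter on the positive integers, and let $\Phi(f)$ be the limit of the sequence $\Phi^{(k)}(f)$ along it, in the compact Hausdorff group $[\wh X,\wh Y]$. Addition and composition are continuous, so all three identities hold for $\Phi$.
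\end{proof}

\subsection{Proofs of the corollaries}

If a finite spectrum $X$ has all of its cells in negative dimensions, then $\pi_i(X)$ is finite for $i\geq0$. The completion maps then give a weak equivalence of infinite loop spaces
\begin{equation}\label{primary}
\Oi X\simeq\prod_p\Oi X^{\sm}_p.
\end{equation}

\begin{proof}[Proof of Corollary \ref{classification}]
For large $c$, the space $(\Oi X)\langle c\rangle$ is likewise the product of the spaces $(\Oi X^\sm_p)\langle c\rangle$. So (2) implies (1).

Conversely, suppose given maps between $(\Oi X)\langle c\rangle$ and $(\Oi Y)\langle c\rangle$ exhibiting the first as a retract of the second. Loop them $m$ times, where $m>c$ is large, and replace $X$ and $Y$ by $\Sigma^{-m}X$ and $\Sigma^{-m}Y$. Then \eqref{primary} applies to both spectra, and we have loop maps
$$\Oi X\xra{f}\Oi Y\xra{f'}\Oi X$$
whose composite is an equivalence. Let $f_p:\Oi\wh X\to\Oi\wh Y$ be the composite of $f$ with the inclusion and projection given by \eqref{primary}, and define $f'_p$ similarly. These are loop maps inducing the $p$--primary parts of $\pi_*f$ and $\pi_*f'$. So $f'_p\circ f_p$ is an equivalence. By Theorem \ref{recovery}, so is $\Phi(f'_p)\circ\Phi(f_p)$, and $\wh X$ is a summand of $\wh Y$. If $f$ is itself an equivalence, then so are $f_p$ and $\Phi(f_p)$.
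\end{proof}

\begin{proof}[Proof of Corollary \ref{faithful}]
If $X$ and $Y$ are finite, then $[X,Y]$ is finitely generated and embeds in $\prod_p[X,Y^\sm_p]$. So it is enough to consider $g:X\to\wh Y$. As there are no essential phantom maps into $\wh Y$, we may assume that $X$ is finite.

After desuspending $g$, we may further assume that $\Oi g$ is null and that \eqref{primary} holds. Let $\hat g:\wh X\to\wh Y$ be the extension of $g$. Since $\Oi X\to\Oi\wh X$ has a section, $\Oi\hat g$ is null. Then $\hat g=\Phi(\Oi\hat g)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mapping}]
One of the two alternatives holds for infinitely many $m$. In the first case, let $X=\Sigma^{-c}\Si K$ and $Y=\Sigma^{-c}\Si L$. In the second, use the Spanier--Whitehead duals of $K$ and $L$ in place of $K$ and $L$. By looping we may increase $c$, and so assume that $\Oi X$ and $\Oi Y$ have finite homotopy groups.

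The given spaces approximate $\Oi X$ and $\Oi Y$ in a range that grows with $m$. Hence the $i^{th}$ Postnikov sections of $\Oi X$ and $\Oi Y$ are equivalent for all $i$. The homotopy classes of such equivalences form a tower of nonempty finite sets. This tower has a nonempty limit, so $\Oi X\simeq\Oi Y$. Now apply Corollary \ref{classification}, and dualize in the second case.
\end{proof}

\section{The Splitting Theorem}\label{splitting section}

We use the Snaith splitting in the following form. If $W$ is a connected space and $QW=\Oi\Si W$, then each map $e_i:\Si QW\to P_i\Si W$ has a right homotopy inverse \cite[Appendix A]{ak}, \cite[\S2.1]{k2}. Restricting this to the fiber gives a map
$$s_i:D_i\Si W\to\Si QW$$
such that $e_i\circ s_i$ is the inclusion of the fiber.

Note also that $X\to\wh X$ induces mod $p$ equivalences on each $D_i$, and hence on each $P_i$. We may therefore identify $(D_i\wh X)^\vee$ with $(D_iX)^\vee$, and $(P_i\wh X)^\vee$ with $(P_iX)^\vee$.

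\begin{lem}\label{cover}
For each finite spectrum $X$, there are a connected space $W$ and a map $w:\Si W\to\wh X$ such that, for all $i\geq1$, the map
$$(D_iw)^\vee:(D_iX)^\vee\to(D_i\Si W)^\vee$$
has a left inverse $\rho_i$.
\end{lem}

\begin{proof}
Choose $k\geq1$ so large that $\Sigma^kX\simeq\Si Z$ for a connected finite complex $Z$. With $A$ and $t$ as in Proposition \ref{retraction}, let $W=Z\sm BA_+$, and let
$$w=1\sm t:\Si W\simeq X\sm S^k\sm BA_+\to X\sm\wh S.$$
The dual of $w^{\sm i}$ is obtained, equivariantly, by applying $F(Z^{\sm i},-)$ to the map
$$\wh S\sm(S^k)^{\sm i}\to(BA^i_+)^\vee$$
of that proposition. So it has a $\Sigma_i$--equivariant left inverse. Taking homotopy fixed points gives $\rho_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{splitting}]
Write $\Oi_0$ for the basepoint component of $\Oi$. Since the homotopy groups of $X$ are finitely generated, $\Oi_0X\to\Oi_0\wh X$ is a mod $p$ homology equivalence. Since $W$ is connected, $\Oi w$ lands in $\Oi_0\wh X$. Let $\lambda_i$ be the composite
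\begin{multline*}
(\Si\Oi X)^\vee\to(\Si\Oi_0X)^\vee\simeq(\Si\Oi_0\wh X)^\vee\\
\xra{(\Oi w)^\vee}(\Si QW)^\vee\xra{s_i^\vee}(D_i\Si W)^\vee\xra{\rho_i}(D_iX)^\vee.
\end{multline*}

Let $\nu_i:D_iX\to P_iX$ be the inclusion of the fiber. Naturality of the tower with respect to $w$ gives
$$\lambda_i\circ e_i^\vee=\rho_i\circ(D_iw)^\vee\circ\nu_i^\vee=\nu_i^\vee.$$
We now induct on $j$, starting from $P_0X=*$, and use the cofibration sequence
$$(P_{j-1}X)^\vee\to(P_jX)^\vee\xra{\nu_j^\vee}(D_jX)^\vee.$$
By the inductive hypothesis, the first $j-1$ components of the map in the theorem restrict to an equivalence on $(P_{j-1}X)^\vee$. The last component is $\nu_j^\vee$. So the whole map is an equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{collapse}]
As $Y$ is finite, $F(E,\wh Y)=E^\vee\sm Y$ for all $E$. So $e_j^*$ is injective when $X$ is finite, by Theorem \ref{splitting}.

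In general, write $X$ as a filtered homotopy colimit of finite spectra $X_\alpha$. The functor $P_j$ preserves this colimit, because its layers do. An element of the kernel of $e_j^*$ restricts to zero on each $P_jX_\alpha$, by the finite case. It is therefore a phantom map into a suspension of $\wh Y$, and is zero by (a).

It follows that all the maps $\wh Y^*(P_{j-1}X)\to\wh Y^*(P_jX)$ are injective. This says that the spectral sequence has no nonzero differentials.
\end{proof}

\section{Examples and remarks}\label{examples}

\begin{ex}
Corollary \ref{classification} fails for spectra of finite type. The spectrum $BP$ is indecomposable, but Wilson \cite{wilson} shows that $\Oi BP$ is a product of zeroth spaces of suspensions of the spectra $BP\langle n\rangle$.
\end{ex}

\begin{ex}
Theorem \ref{recovery} cannot be extended even to desuspensions of suspension spectra of finite type. By the Kahn--Priddy theorem \cite{kp}, $\Oi S^{-1}$ is, at $p$, a retract of $\Oi\Sigma^{-1}\Si B\Sigma_p$. However, $\wh S$ is not a summand of the completion of $\Si B\Sigma_p$.
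\end{ex}

\begin{ex}
The homomorphisms $\Phi$ are not in general injective. At an odd prime, Sullivan's splitting of $\Oi_0S$ into the image and the cokernel of $J$ gives a nontrivial idempotent self map of $\Oi\wh S^{-1}$. Its image under $\Phi$ is an idempotent in $\Z_p$, and so is $0$ or $1$.
\end{ex}

\begin{rem}
The functor $\Phi$ is constructed only on homotopy categories, and its construction involves the choice of an ultrafilter. We do not know whether, like the functors $\Phi_n$, it can be realized by a homotopy coherent functor from all spaces to spectra. Nor does Corollary \ref{faithful} settle the generating hypothesis: our test spaces are the spaces $BA_{r+}\sm Z$, where Freyd asks for spheres.
\end{rem}

\end{document}
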